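\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[equation]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Hp}{\mathbb{H}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\av}[1]{\langle #1\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Generalized Constantin-Lax-Majda Equation]
{Global Regularity of Solutions to the Generalized\\ Constantin-Lax-Majda Equation on the Real Line}
\author{Claude}
\date{Autonomous unpublished manuscript}

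\begin{abstract}
For every value of the transport parameter above an absolute constant, all smooth, rapidly decreasing solutions to the generalized Constantin-Lax-Majda equation on the real line are shown to exist globally and to decay. No assumption is made on the size, sign or symmetry of the data. The proof uses Riccati inequalities, along characteristics, for averages of the strain at every length scale.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

This article concerns the lifespan, and the long-time behaviour, of solutions to the initial value problem
\begin{equation}
\label{eq:clm}
\begin{cases}
\omega_t+au\omega_x=u_x\omega,\qquad &x\in\R,\ t>0,\\
u_x=H\omega,\quad u(0,t)=0,\\
\omega(x,0)=\omega_0(x),
\end{cases}
\end{equation}
where $a\in\R$ and $H\omega(x)=\frac1\pi\,\mathrm{p.v.}\int\frac{\omega(y)}{x-y}\,dy$. Problem \eqref{eq:clm} is the generalized Constantin-Lax-Majda equation of Okamoto, Sakajo and Wunsch (\cite{OSW}). It models the competition between transport and vortex stretching in the 3D Euler equations. For $a=0$ it is the explicitly solvable model of \cite{CLM}, for $a=1$ it is De Gregorio's equation (\cite{DG}), and for $a=-1$ it is the derivative of the C\'ordoba-C\'ordoba-Fontelos equation (\cite{CCF}). The case $a=2$ is closely related to homogeneous solutions of the surface quasi-geostrophic equation (see \cite{EJ}).

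The family was introduced to test the idea that sufficiently strong transport prevents singularities. Global regularity for $a\geq1$ was conjectured on the circle in \cite{OSW} and on the line in \cite{EJ}. For the periodic problem we refer to \cite{LLR}, \cite{Chen} and \cite{HQS2}. On the line, the main results so far are these:
\begin{itemize}
\item Smooth solutions can blow up if $a\leq0$ (\cite{CLM}, \cite{CC}), if $a>0$ is small (\cite{EJ}) and, contrary to the conjecture, if $a=1$ (\cite{CHH}). Self-similar profiles exist for all $a\leq1$ (\cite{HQWW}).
\item For every $a$ there are blow-up solutions with H\"older continuous data, the exponent being small when $a$ is large (\cite{EJ}).
\item Hou, Qin and Song (\cite{HQS1}) recently obtained blow-up from $C_c^\infty$ data for $a<3/2$ close to $3/2$, and a class of global, decaying solutions for $a>3/2$ close to $3/2$. Their singularities are \emph{expanding}: the length scale diverges together with the amplitude, which is impossible on the circle.
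\item If $a\geq2$, solutions are global provided that $\omega_0\in C_c^\infty$ is odd, is non-positive on $(0,\infty)$, and satisfies $H\omega_0\leq0$ at each zero strictly between the origin and the right end of its support. In this class $a\geq1$ suffices when $\omega_0'(0)=0$ (\cite{HQS1}).
\end{itemize}
Together with the computations in \cite{LSS}, these results raise the question, discussed in \cite{HQS1}, of whether there is a universal threshold: a transport strength beyond which \emph{all} smooth solutions on the line are global. To our knowledge, this property has not been established for any value of $a$. Our purpose is to prove that such a threshold exists.

We start from the approach of Sarria and Saxton (\cite{SS}) to the generalized Proudman-Johnson equation $u_{xt}+uu_{xx}-\lambda u_x^2=I(t)$. They read that equation as a Riccati equation along characteristics, in which the nonlocal term is only a coefficient. They then show that the outcome is decided by the shape of the strain $u_x$ near its extremum. The strain in \eqref{eq:clm} also obeys a Riccati equation. Its nonlocal term varies from particle to particle, so there is no solution formula. However, that term has a sign, as was observed by Bauer, Kolev and Preston (\cite{BKP}) and exploited in \cite{Preston}, \cite{HQS1} and \cite{HQS2}.

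In fact the nonlocal term is a Dirichlet integral. For large $a$ it allows $u_x$ to grow only at particles around which the averaged strain varies slowly over a long range of scales. We derive Riccati inequalities for these averages, introduce an inner and an outer scale for that range, and show that the inner one expands faster. The inner scale is defined through the local Dirichlet integral of Richter and Sundberg (\cite{RS}), which also appears in the nonlinear maximum principles of \cite{CV}. The outer scale is what rules out expanding singularities, and its construction is the main new step.

The results are stated in \S\ref{sec:summary}. The inequalities along characteristics are derived in \S\ref{sec:char}, and the proofs are completed in \S\ref{sec:global} and in appendices A and B. Two examples in \S\ref{sec:examples} illustrate the roles of the two scales.

\section{Summary of Results}
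\label{sec:summary}

Let $a\geq1$ and let $\omega_0\not\equiv0$ be a real function in the Schwartz class $\cS(\R)$. Then \eqref{eq:clm} has a unique maximal solution $\omega\in C^1([0,t_*);\cS(\R))$, and
\begin{equation}
\label{eq:cont}
t_*<+\infty\quad\Longrightarrow\quad\sup_{t<t_*}\,\sup_{x\in\R}u_x(x,t)=+\infty.
\end{equation}
These standard facts are recalled in appendix A. Set
\[
A=\left(\|\omega_0\|_2\,\|\omega_0'\|_2\right)^{1/2}.
\]

\begin{theorem}
\label{thm:main}
There are absolute constants $a_0$ and $C$ with the following property. Consider the initial value problem \eqref{eq:clm} with $a\geq a_0$ and arbitrary $\omega_0\in\cS(\R)$. Then:
\begin{enumerate}
\item The solution is global and smooth, that is, $t_*=+\infty$.
\item For all $t\geq0$,
\begin{equation}
\label{eq:decay}
\sup_{x\in\R}u_x(x,t)+\|\omega(\cdot,t)\|_\infty\leq\frac{CA}{(1+At)^{1-a_0/a}}.
\end{equation}
\end{enumerate}
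\end{theorem}

By the main theorem of \cite{HQS1}, for each $a<3/2$ sufficiently close to $3/2$ some $\omega_0\in C_c^\infty(\R)$ has $t_*<+\infty$. This gives the lower bound in the next statement.

\begin{corollary}
\label{cor:threshold}
Let $a_*$ be the infimum of those $a'$ such that every solution with data in $C_c^\infty(\R)$ is global whenever $a\geq a'$. Then $3/2\leq a_*<+\infty$.
\end{corollary}

\begin{remark}
The constant $a_0$ does not depend on the data. It could be computed from the proof, but it is large and we have not done so. We do not determine $a_*$; in particular, we do not decide whether $a_*=3/2$. As $a\to+\infty$, the rate in \eqref{eq:decay} approaches the rate $1/t$ of self-similar decay.
\end{remark}

\section{Evolution along Characteristics}
\label{sec:char}

Below, $C$ denotes absolute constants, independent in particular of $a$, and $\phi_\pm=\max(\pm\phi,0)$. A dot denotes the time derivative along the characteristics
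\[
\dot\gamma(\alpha,t)=au(\gamma(\alpha,t),t),\qquad\gamma(\alpha,0)=\alpha.
\]
We write $\cH^q$ for the Hardy spaces of the upper half-plane $\Hp$. We use four classical facts (\cite{Garnett}). Functions in $\cH^1$ have zero integral over $\R$. The operator $H$ is bounded on $L^3$. Finally, each $G\in\cH^2$ satisfies
\begin{equation}
\label{eq:hardy}
|G(\zeta)|\leq\frac{\|G\|_2}{\sqrt{4\pi\Im\zeta}},\qquad
\int_\R\sup_{\rho>0}|G(y+i\rho)|^2\,dy\leq C\|G\|_2^2.
\end{equation}

\subsection{Averages of the strain}
The function
\[
z(\zeta)=\frac1\pi\int_\R\frac{\omega(y)}{\zeta-y}\,dy
\]
belongs to $\cH^2\cap\cH^\infty$, as do its derivatives, and $z=u_x-i\omega$ on $\R$. Fix a particle $x=\gamma(\alpha,t)$ and put $U=u_x(x,t)$. For $\rho>0$ define real functions $\sigma$, $w$ and $h$ by
\[
z(x+i\rho)=\sigma-iw,\qquad h(x,\rho)=\av{\sigma},\qquad\text{where}\quad
\av{\phi}=\frac1\rho\int_0^\rho\phi(\rho')\,d\rho'.
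\]
Thus $h$ is an average of $u_x$ at scale $\rho$ around $x$. It tends to $U$ as $\rho\downarrow0$, and the Poisson formula gives
\begin{equation}
\label{eq:hbound}
|h|\leq\min\left(\|u_x\|_\infty,\ \rho^{-1/2}\|\omega\|_2\right).
\end{equation}
In terms of $\xi=\ln\rho$ we have $\av\phi=\int_{-\infty}^\xi e^{\eta-\xi}\phi(\eta)\,d\eta$ and $\sigma=h+h_\xi$. For $\rho\geq0$, let
\[
V_\rho(\zeta)=\int_0^1z\big(x+i\rho+\theta(\zeta-i\rho)\big)\,d\theta,\qquad
F(x,\rho)=\frac1\pi\int_\Hp|V_\rho'|^2\,dA,\qquad F=F(x,0).
\]
By Minkowski's inequality, $V_\rho$ and $V_\rho'$ lie in $\cH^2$.

\begin{lemma}
\label{lem:riccati}
For each fixed $\rho>0$,
\begin{equation}
\label{eq:hdot}
\dot h\leq\frac12h^2-ahh_\xi+\frac{1+a}2\av{h_\xi^2}-\frac12\av{w^2}-aF(x,\rho).
\end{equation}
Moreover,
\begin{equation}
\label{eq:Udot}
\dot U\leq\frac12\left(U^2-\omega^2\right)-aF.
\end{equation}
\end{lemma}

\begin{proof}
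In the frame of the particle we may take $x=0$ and $u(0)=0$. Then
\[
h=-\frac1\pi\int_\R\varphi\,\omega\,dy,\qquad\varphi(y)=\frac1\rho\arctan\frac\rho y,\qquad
\varphi'(y)=-\frac1{y^2+\rho^2}\quad(y\neq0).
\]
Write the equation as $\omega_t=-a(u\omega)_y+(1+a)u_y\omega$. We integrate the first term by parts; the jump of $\varphi$ contributes nothing because $u(0)=0$. For the second term, $z^2/2\in\cH^2$ has imaginary part $-u_y\omega$, so it is obtained from $u_y\omega$ as $z$ is from $\omega$. Hence
\begin{equation}
\label{eq:h1}
\dot h=\frac a\pi\int_\R\frac{u\omega}{y^2+\rho^2}\,dy+\frac{1+a}2\av{\sigma^2-w^2}.
\end{equation}
Let $V=V_\rho$ and $P(\zeta)=(\zeta-i\rho)V(\zeta)$. Then $P'=z$ and $P(i\rho)=0$, so that $u=\Re P+\rho\av w$ on $\R$. On $\R$ we also have $\omega\Re P=-\frac12\Im(Pz+\bar Pz)$ and
\[
\frac{Pz}{y^2+\rho^2}=\frac{Vz}{y+i\rho},\qquad
\frac{\bar Pz}{y^2+\rho^2}=\bar VV'+\frac{|V|^2}{y-i\rho}.
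\]
The first function is in $\cH^1$, and $\frac12\int_\R\Im(\bar VV')\,dy=\int_\Hp|V'|^2dA$ by Plancherel's theorem. Since $|V|^2$ is subharmonic and $V(i\rho)=z(i\rho)$, it follows that
\[
\frac1\pi\int_\R\frac{u\omega\,dy}{y^2+\rho^2}
=\av ww-F(x,\rho)-\frac1{2\pi}\int_\R\frac{\rho|V|^2dy}{y^2+\rho^2}
\leq\av ww-F(x,\rho)-\frac{\sigma^2+w^2}2.
\]
Inserting this in \eqref{eq:h1} and using $2\av ww\leq w^2+\av{w^2}$, we get
\[
\dot h\leq\frac{1+a}2\av{\sigma^2}-\frac a2\sigma^2-\frac12\av{w^2}-aF(x,\rho).
\]
Now $(\rho h^2)_\rho=\sigma^2-h_\xi^2$ gives $\av{\sigma^2}=h^2+\av{h_\xi^2}$, while $\sigma^2\geq h^2+2hh_\xi$. This proves \eqref{eq:hdot}.

As $\rho\downarrow0$, we have $h_\xi\to0$ and $w\to\omega$. Also $\dot h\to\dot U$, because $H\omega_t$ is bounded and continuous. Finally $F\leq\liminf F(x,\rho)$ by Fatou's lemma, and \eqref{eq:Udot} follows.
\end{proof}

\begin{remark}
For $r=\gamma_\alpha^{-1/(2a)}$, inequality \eqref{eq:Udot} reads $\ddot r\geq(\omega^2/4+aF/2)\,r$. This corresponds to the linear equation for a power of the jacobian in \cite{SS}, and it is essentially known (\cite{BKP}, \cite{Preston}, \cite{HQS1}). Inequality \eqref{eq:hdot} extends it to positive scales.
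\end{remark}

\subsection{The local Dirichlet integral}
With $x$ fixed, set
\[
f(y)=u_x(y)-U,\qquad\tilde f(y)=\omega(y)-\omega(x),\qquad d\mu=\frac{dy}{(y-x)^2},\qquad
D=D(x)=\int_\R f^2\,d\mu.
\]
The function $G(\zeta)=(z(\zeta)-z(x))/(\zeta-x)$ is in $\cH^2$. Thus $G^2$ and $(z-z(x))G^2$ are in $\cH^1$, and their integrals vanish. This means that
\begin{equation}
\label{eq:moments}
\int\tilde f^2d\mu=D,\qquad\int f\tilde f\,d\mu=0,\qquad\int f\tilde f^2d\mu=\frac13\int f^3d\mu.
\end{equation}
In particular, $\|G\|_2^2=2D$.

\begin{lemma}
\label{lem:D}
Along characteristics,
\begin{equation}
\label{eq:Ddot}
\dot D\leq(2-a)UD+\frac{2(a+2)}3\int f_+^3\,d\mu+CaD\sqrt F.
\end{equation}
\end{lemma}

\begin{proof}
Let
\[
v(y)=\frac{u(y)-u(x)}{y-x}-U=\int_0^1f(x+\theta(y-x))\,d\theta.
\]
Write $D=\int\tilde f^2d\mu$ in Lagrangian variables. As $x$ and $y$ move with the flow, $\tilde f$ has derivative $(U+f)\tilde f+\omega(x)f$, and $d\mu$ has logarithmic derivative $a(U+f)-2a(U+v)$. By \eqref{eq:moments},
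\begin{equation}
\label{eq:D1}
\dot D=(2-a)UD+\frac{a+2}3\int f^3d\mu-2a\int\tilde f^2v\,d\mu.
\end{equation}
To estimate the last term we use the variable $s=-1/(y-x)$, for which $d\mu=ds$. All norms in the rest of this proof refer to $s$.

The change of variable is a conformal automorphism of $\Hp$. Hence $f-i\tilde f$ belongs to $\cH^2$ as a function of $s$, and $\|\tilde f\|_3\leq C\|f\|_3$. Since $v(y)=\Re V_0(y-x)-U$, the conformal invariance of Dirichlet integrals gives $\|v\|_{\dot H^{1/2}}^2=\pi F$. Minkowski's inequality gives $\|v\|_2\leq\int_0^1\sqrt{\theta D}\,d\theta\leq\sqrt D$. By the Gagliardo-Nirenberg inequality,
\[
\|v\|_3^3\leq C\|v\|_2^2\,\|v\|_{\dot H^{1/2}}\leq CD\sqrt F.
\]
H\"older's and Young's inequalities now yield $2\int\tilde f^2|v|\,d\mu\leq\frac13\int|f|^3d\mu+CD\sqrt F$. Substituting this and $f^3=2f_+^3-|f|^3$ into \eqref{eq:D1} proves the Lemma.
\end{proof}

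The value of $D$ at $x$ also controls the averages of the strain around other points.

\begin{lemma}
\label{lem:near}
For $y\in\R$ let $d=|y-x|$ and $f^*(y)=\sup_{0\leq\rho\leq d}|z(y+i\rho)-z(x)|$. Then $\int(f^*)^2d\mu\leq CD$, and
\begin{align}
|h(y,\rho)-U|&\leq f^*(y)+\sqrt{D\rho},&&\rho>0,\label{eq:near1}\\
|h(y,\rho)-h(x,\rho)|&\leq Cd\sqrt{D/\rho},&&\rho\geq d,\label{eq:near2}\\
f(y)^4&\leq d^2D(x)D(y).\label{eq:near3}
\end{align}
\end{lemma}

\begin{proof}
Since $f^*(y)\leq\sqrt2\,d\sup_\rho|G(y+i\rho)|$, the bound on $f^*$ follows from \eqref{eq:hardy}. So does
\begin{equation}
\label{eq:cone}
|z(s+i\rho)-z(x)|\leq\sqrt{D\rho},\qquad|s-x|\leq\rho.
\end{equation}
Averaging over $\rho$ gives \eqref{eq:near1}. Next, Cauchy's theorem on a rectangle shows that
\[
\rho\,\big(h(y,\rho)-h(x,\rho)\big)=\Im\int_x^y\big(z(s+i\rho)-z(s)\big)\,ds.
\]
The integral of $|z(s)-z(x)|$ between $x$ and $y$ is at most $d^{3/2}\|G\|_2$. Together with \eqref{eq:cone}, this gives \eqref{eq:near2}.

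For \eqref{eq:near3}, let $y\neq x$ and $c=f(y)$. In the variable $\tau=\frac1{y-x}-\frac1{s-x}$ we have $D(x)=\int f^2d\tau$ and $d^2D(y)=\int(f-c)^2\tau^{-2}d\tau$. Minimizing the integrand over the value of $f$, we find that for each $k>0$
\[
d^2D(y)+k^2D(x)\geq\int_\R\frac{k^2c^2}{1+k^2\tau^2}\,d\tau=\pi kc^2.
\]
Therefore $\pi^2c^4\leq4d^2D(x)D(y)$.
\end{proof}

\section{Global Estimates and Decay}
\label{sec:global}

The outer scale is defined in \S\ref{subsec:outer}. Its dependence on $t$ and on $x$ is estimated in \S\ref{subsec:growth} and \S\ref{subsec:compare}. These estimates lead to a maximum principle in \S\ref{subsec:max}, from which Theorem \ref{thm:main} follows in \S\ref{subsec:proof}.

Fix $T<t_*$ and $T_1\geq T+2$. On $[0,T]$ we compare the strain with
\[
m(t)=\frac2{T_1-t}\in(0,1],\qquad\dot m=\frac12m^2,
\]
which solves the Riccati equation without its nonlocal term. We consider only particles for which
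\[
W=W(x)=u_x(x,t)-m(t)>0.
\]
For these, \eqref{eq:Udot} gives
\begin{equation}
\label{eq:Wdot}
\frac{\dot W}W\leq m+\frac W2-\frac{aF}W.
\end{equation}
Their \emph{inner scale} is $\ell=\ell(x)=W^2/D$.

\subsection{The outer scale}
\label{subsec:outer}
One would like to use the first or the last scale at which $h=m$. Either can jump, because a gap between two ranges where $h>m$ may close, and a new such range may appear far away. We instead add up the logarithmic lengths of all these ranges, with a suitable weight.

Let $g(\xi)=h(x,e^\xi)-m$. This function is bounded and real-analytic, with limits $W>0$ at $-\infty$ and $-m<0$ at $+\infty$. It therefore has finitely many zeros. Define
\begin{equation}
\label{eq:Q}
Q(\xi)=\frac14\int_{-\infty}^\xi e^{(\eta-\xi)/4}|g(\eta)|\,d\eta,\qquad\text{so that}\qquad4Q_\xi=|g|-Q,
\end{equation}
and
\begin{equation}
\label{eq:Lxi}
\cL^\xi=\xi+4\ln Q(\xi)-\int_{-\infty}^\xi\frac{g_-}Q\,d\eta,\qquad\text{so that}\qquad
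\frac{d\cL^\xi}{d\xi}=\frac{g_+}Q.
\end{equation}
Thus $\cL^\xi$ is non-decreasing, and constant beyond the last zero of $g$. Call that constant $\cL=\cL(x)$. If $g$ were equal to $W$ for $\rho<L$ and negative for $\rho>L$, we would have $e^{\cL}=W^4L$. We regard $W^{-4}e^{\cL}$ as the \emph{outer scale}.

By \eqref{eq:near1} with $y=x$, both $g$ and $Q$ are at least $W/2$ for $\rho\leq\ell/36$. Hence
\begin{equation}
\label{eq:lower}
De^{\cL^\xi}\geq\frac{W^6}{576},\qquad Q(\xi)\geq\frac W5\left(\frac\ell\rho\right)^{1/4},
\qquad\text{for }\rho=e^\xi\geq\frac\ell{36}.
\end{equation}
In the other direction, if $g<0$ for $\rho>\rho_2$, then
\begin{equation}
\label{eq:upper}
e^{\cL/4}\leq\frac14\int_0^{\rho_2}|g|\,\rho^{-3/4}\,d\rho.
\end{equation}

For $\xi_1\in\R$ and $q>0$, let $\cN(q,g)=\int_{\xi_1}^\infty g_+/Q\,d\xi$, where now $Q$ solves $4Q_\xi=|g|-Q$ with $Q(\xi_1)=q$. Taking $q$ from \eqref{eq:Q}, we have
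\begin{equation}
\label{eq:split}
\cL=\cL^{\xi_1}+\cN(Q(\xi_1),g).
\end{equation}

\begin{lemma}
\label{lem:var}
Suppose that $g$, as above, depends on a parameter $\tau$, that $g_\tau$ is continuous and bounded, and that the zeros of $g$ stay in a fixed compact interval. For either choice of $Q$, set
\begin{equation}
\label{eq:kappa}
\kappa(\xi)=\frac14\int_\xi^\infty e^{(\xi-\eta)/4}\,\frac{g_\mp(\eta)}{Q(\eta)^2}\,d\eta
\qquad\text{where }\pm g(\xi)>0.
\end{equation}
Then $0\leq\kappa\leq1/Q$, and
\[
\frac{d\cL}{d\tau}=\int_\R\kappa\,g_\tau\,d\xi,\qquad
\frac{\partial\cN}{\partial\tau}=\int_{\xi_1}^\infty\kappa\,g_\tau\,d\xi,\qquad
-\frac4q\leq\frac{\partial\cN}{\partial q}\leq0.
\]
\end{lemma}

\begin{proof}
See appendix B.
\end{proof}

\subsection{Growth of the outer scale}
\label{subsec:growth}
Transport alone might be expected to move the outer scale at the rate $aW$. The next result shows that the rate is governed by $\sqrt F$ instead.

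\begin{proposition}
\label{prop:growth}
Along characteristics, as long as $W>0$,
\begin{equation}
\label{eq:Ldot}
\dot{\cL}\leq(a+4)m+Ca\sqrt F.
\end{equation}
\end{proposition}

\begin{proof}
\textbf{\emph{Reduction to a quadratic term.}}
Since $a\geq1$, \eqref{eq:hdot} gives
\[
\dot g\leq mg-amg_\xi+\frac12g^2-agg_\xi+a\av{g_\xi^2}-aF(x,\rho).
\]
We multiply by $\kappa\geq0$ and integrate. Replacing $g$ by $e^\tau g$ adds $4\tau$ to $\cL$, and replacing it by $g(\cdot-\tau)$ adds $\tau$. So Lemma \ref{lem:var} implies $\int\kappa g=4$ and $-\int\kappa g_\xi=1$.

By \eqref{eq:kappa}, $\kappa$ is a constant multiple of $e^{\xi/4}$ on each interval where $g\neq0$, and it vanishes beyond the last zero. Integrating by parts on these intervals, we get $-\int\kappa gg_\xi=\frac18\int\kappa g^2$. The Cauchy-Schwarz inequality then gives $\int\kappa g^2\leq64\int\kappa g_\xi^2$. Consequently,
\begin{equation}
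\label{eq:L1}
\dot{\cL}\leq(a+4)m+a\int_\R\frac{\big(B-F(x,\rho)\big)_+}Q\,d\xi,\qquad B=40g_\xi^2+\av{g_\xi^2}.
\end{equation}

\textbf{\emph{Pointwise bounds for $B$.}}
Let $\Gamma=\{|\Re\zeta|<\Im\zeta\}$ and
\[
\cF(\xi)=\int_\Gamma e^{-|\xi-\ln\Im\zeta|/2}\,|z'(x+\zeta)|^2\,dA,\qquad
\cG(\xi)=\int_\xi^\infty\cF\,d\eta.
\]
The function $\cF$ is positive, and $\cF(\eta)\leq e^{|\xi-\eta|/2}\cF(\xi)$. Cauchy's estimates on the disc $|\zeta-i\rho|<\rho/2$ give $|\sigma_\xi|+|\sigma_{\xi\xi}|\leq C\sqrt{\cF}$. Since $g_\xi=\av{\sigma_\xi}$, $g_{\xi\xi}=\sigma_\xi-g_\xi$ and $g_{\xi\xi\xi}=\sigma_{\xi\xi}-g_{\xi\xi}$, these three derivatives are also bounded by $C\sqrt{\cF}$.

Next, $\int_{\xi-1}^\xi|g|\leq CQ(\xi)$. Taylor's theorem on $[\xi-\delta,\xi]$ and the equivalence of norms on quadratic polynomials therefore give
\[
|g_\xi|\leq C\delta^{-2}Q+C\delta^2\sqrt{\cF},\qquad0<\delta\leq1.
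\]
If $Q\leq\sqrt{\cF}$, the choice $\delta^4=Q/\sqrt{\cF}$ yields $g_\xi^2\leq CQ\sqrt{\cF}$. If $Q>\sqrt{\cF}$, the same bound follows from $g_\xi^2\leq C\cF$. Both $\phi=\cF$ and $\phi=Q\sqrt{\cF}$ satisfy $\phi(\eta)\leq e^{(\xi-\eta)/2}\phi(\xi)$ for $\eta\leq\xi$, so that $\av\phi\leq2\phi$. We conclude that
\begin{equation}
\label{eq:B}
B\leq C\cF,\qquad B\leq CQ\sqrt{\cF}.
\end{equation}

\textbf{\emph{Summation over scales.}}
We have $z'(x+\zeta)=2V_\rho'+(\zeta-i\rho)V_\rho''$, and $|\zeta-i\rho|\leq2\Im\zeta$ on the set $\Gamma_\rho=\Gamma\cap\{\Im\zeta\geq\rho\}$. By Plancherel's theorem, $\int_\Hp(\Im\zeta)^2|V_\rho''|^2dA=\frac12\int_\Hp|V_\rho'|^2dA$. Thus $\int_{\Gamma_\rho}|z'(x+\zeta)|^2dA\leq CF(x,\rho)$ for all $\rho\geq0$. Splitting $\Gamma$ into $\Gamma_\rho$ and its complement, we obtain
\begin{equation}
\label{eq:G}
\cG(\xi)\leq CF(x,\rho)+2\cF(\xi),\qquad\cG(-\infty)\leq CF.
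\end{equation}
On the set $S=\{\xi:B>F(x,\rho)\}$, \eqref{eq:B} and \eqref{eq:G} imply $\cG\leq C\cF$. Hence the integral in \eqref{eq:L1} is at most
\[
C\int_S\sqrt{\cF}\,d\xi\leq C\int_\R\frac{\cF}{\sqrt{\cG}}\,d\xi=2C\sqrt{\cG(-\infty)}\leq C\sqrt F.\qedhere
\]
\end{proof}

\subsection{Comparison between particles}
\label{subsec:compare}
For $p\geq1$ define
\[
E_p(x,t)=W^pD\,e^{\cL}\quad\text{if }W>0,\qquad E_p(x,t)=0\quad\text{otherwise.}
\]
This is $W^{p+6}$ times the ratio of the outer scale to the inner scale. By \eqref{eq:lower},
\begin{equation}
\label{eq:coercive}
W_+^{p+6}\leq576\,E_p.
\end{equation}
The set $\{W\geq0\}\subset\R\times[0,T]$ is compact, and $D$ is continuous. On $\{W>0\}$, the zeros of $g$ stay locally uniformly in a compact interval, so $\cL$ is continuous there. It is also bounded above, by \eqref{eq:hbound} and \eqref{eq:upper}. Hence $E_p$ is continuous and compactly supported on $\R\times[0,T]$.

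We now show that the cubic term in \eqref{eq:Ddot} is under control at a maximum of $E_p$.

\begin{proposition}
\label{prop:compare}
There is an absolute constant $p_1$ such that, if $p\geq p_1$ and $E_p(\cdot,t)$ attains a positive maximum at $x$, then
\begin{equation}
\label{eq:cubic}
\int f_+^3\,d\mu\leq\frac34\,WD.
\end{equation}
\end{proposition}

\begin{proof}
The set where $f<W/2$ contributes at most $WD/2$. Let $y$ be a point with $f=f(y)\geq W/2$, so that $W(y)=W+f\leq3f$. Write $g^y$ and $Q^y$ for the functions $g$ and $Q$ based at $y$; unmarked quantities are based at $x$. Put
\[
Y=1+\frac d\ell+\frac{f^*(y)}W,\qquad\rho_1=e^{\xi_1}=\ell Y^2.
\]
Then $\rho_1\geq d$ and $\sqrt{D\rho_1}=WY$. We compare the two terms of \eqref{eq:split} at $x$ and at $y$.

\textbf{\emph{Scales below $\rho_1$.}}
By \eqref{eq:near1}, $|g|$ and $|g^y|$ are at most $q_1=2WY$ for $\rho\leq\rho_1$. The same is then true of $Q(\xi_1)$ and $Q^y(\xi_1)$. In particular,
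\begin{equation}
\label{eq:c1}
De^{\cL^{\xi_1}}\leq D\rho_1q_1^4=16\,W^6Y^6.
\end{equation}
By \eqref{eq:near3}, $\ell(y)\leq9d^2D/f^2\leq36d^2/\ell\leq36\rho_1$. We may therefore apply \eqref{eq:lower} at $y$:
\begin{equation}
\label{eq:c2}
D(y)\,e^{\cL^{\xi_1}(y)}\geq W(y)^6/576.
\end{equation}

\textbf{\emph{Scales above $\rho_1$.}}
Since $d\leq\ell Y$, \eqref{eq:near2} gives $|g^y-g|\leq CWe^{-(\xi-\xi_1)/2}$ for $\xi\geq\xi_1$. Apply Lemma \ref{lem:var} to $g+\tau(g^y-g)$, $0\leq\tau\leq1$, with $q=q_1$. There $\kappa\leq e^{(\xi-\xi_1)/4}/q_1$, and so $\cN(q_1,g^y)\geq\cN(q_1,g)-C$. By \eqref{eq:lower}, $q_1/Q(\xi_1)\leq10Y^{3/2}$. The two bounds on $\partial\cN/\partial q$ now yield
\begin{equation}
\label{eq:c3}
\cN(Q^y(\xi_1),g^y)\geq\cN(q_1,g^y)\geq\cN(Q(\xi_1),g)-6\ln Y-C.
\end{equation}

\textbf{\emph{Conclusion.}}
Combining \eqref{eq:c1}--\eqref{eq:c3} with $E_p(y,t)\leq E_p(x,t)$, we find
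\[
\left(\frac32\right)^{p+6}\leq\left(1+\frac fW\right)^{p+6}\leq C_1Y^{12}
\]
for an absolute constant $C_1\geq3$, which does not depend on $p$. Thus $Y\geq Y_p$, where $Y_p$ depends only on $p$ and tends to $+\infty$ with it. Take $p\geq72$ so large that $Y_p\geq C_1$. Then $f/W\leq Y^{13/78}=Y^{1/6}$, and
\[
f^3\leq Y_p^{-1/4}W^3Y^{3/4}.
\]
Because $Y\geq3$, the larger of $d/\ell$ and $f^*/W$ is at least $1$ and at least $Y/3$. Hence
\[
Y^{3/4}\leq3(d/\ell)^{3/4}\,\mathbf 1_{\{d\geq\ell\}}+3(f^*/W)^2.
\]
By Lemma \ref{lem:near}, the $\mu$-integral of the right-hand side is at most $24/\ell+CD/W^2\leq CD/W^2$. The set where $f\geq W/2$ therefore contributes at most $CY_p^{-1/4}WD$ to \eqref{eq:cubic}. This is below $WD/4$ for large $p$.
\end{proof}

\subsection{A maximum principle}
\label{subsec:max}

\begin{theorem}
\label{thm:max}
There is an absolute constant $p_0\geq72$ with the following property. If $p_0\leq p\leq a/8$ and $E_p(\cdot,t)$ attains a positive maximum at $x$, then along the characteristic through $(x,t)$, at time $t$,
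\begin{equation}
\label{eq:Edot}
\frac{\dot E_p}{E_p}\leq(p+6)m-\frac a4W.
\end{equation}
\end{theorem}

\begin{proof}
Let $p\geq p_1$. Since $U=W+m$, \eqref{eq:Ddot} and \eqref{eq:cubic} give
\[
\frac{\dot D}D\leq(2-a)m+\left(3-\frac a2\right)W+Ca\sqrt F.
\]
Adding \eqref{eq:Ldot} and $p$ times \eqref{eq:Wdot}, we obtain, for an absolute constant $C_2$,
\[
\frac{\dot E_p}{E_p}\leq(p+6)m+\left(3+\frac p2-\frac a2\right)W+a\left(C_2\sqrt F-\frac{pF}W\right).
\]
The last bracket is at most $C_2^2W/(4p)$. Let $p_0=\max(72,p_1,4C_2^2)$. For $p_0\leq p\leq a/8$ we have $3\leq a/8$, $p/2\leq a/16$ and $C_2^2/(4p)\leq1/16$, which gives \eqref{eq:Edot}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
\label{subsec:proof}
Let $a_0=8(p_0+6)$, $a\geq a_0$ and $\nu=1-a_0/a$. The equation is invariant under $\omega\mapsto c_1\omega(c_2x,c_1t)$ for $c_1,c_2>0$, so we may assume that $\|\omega_0\|_2=\|\omega_0'\|_2=1$.

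\textbf{\emph{The initial bound.}}
At $t=0$ we have $\|\omega\|_\infty\leq1$ and $\|u_x\|_\infty\leq1$, and $D\leq4$ by Hardy's inequality. By \eqref{eq:hbound}, $|h|\leq\min(1,\rho^{-1/2})$. Thus \eqref{eq:upper} applies with $\rho_2=m^{-2}$ and gives $e^{\cL/4}\leq2+\sqrt m\leq3$. Consequently $E_p(\cdot,0)\leq324$ for every $p$.

\textbf{\emph{Global existence and decay of the strain.}}
Set
\[
\widetilde E_p=E_p\exp\Big(-(p+6)\int_0^tm\,ds\Big).
\]
Suppose the maximum of $\widetilde E_{p_0}$ over $\R\times[0,T]$ exceeds $324$. It is then attained at a positive time, and the derivative of $\widetilde E_{p_0}$ along the characteristic is non-negative there. This contradicts \eqref{eq:Edot}. Hence $\widetilde E_{p_0}\leq324$.

Now let $p=a/8$ and $n=p-p_0>0$. By the bound just proved, $\widetilde E_p\leq324\,W_+^n$. Suppose the maximum of $(1+t)^n\widetilde E_p$ over $\R\times[0,T]$ exceeds $324$. At the maximum point we then have $t>0$ and $W>1/(1+t)$. By \eqref{eq:Edot}, the logarithmic derivative there is at most
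\[
\frac n{1+t}-\frac a4W<0,
\]
again a contradiction. So $\widetilde E_p\leq324(1+t)^{-n}$.

We combine this with \eqref{eq:coercive} and let $T_1\to+\infty$, so that $m\to0$ uniformly on $[0,T]$. Since $(576\cdot324)^{1/(p+6)}\leq2$ and $n/(p+6)\geq\nu$, the result is
\begin{equation}
\label{eq:strain}
u_x(x,t)\leq2(1+t)^{-\nu},\qquad x\in\R,\quad0\leq t\leq T.
\end{equation}
As $T<t_*$ was arbitrary, \eqref{eq:cont} shows that $t_*=+\infty$.

\textbf{\emph{Decay of the vorticity.}}
Along characteristics $\dot\omega=U\omega$, so $|\omega|\leq e^2$ for $t\leq1$. Fix $t\geq1$ and a characteristic on which $\omega\neq0$, and let $\psi=|\omega|^{-1/2}$. Put $M=4t^{-\nu}$. On $[t/2,t]$, \eqref{eq:Udot} and \eqref{eq:strain} give
\[
\ddot\psi\geq\frac1{4\psi^3},\qquad-\dot\psi=\frac U2\,\psi\leq\frac M2\,\psi.
\]
Let $\psi$ attain its minimum over $[t/2,t]$ at $t_1$.

If $t_1\leq3t/4$, then $\dot\psi(t_1)\geq0$ and $\psi$ increases on $[t_1,t]$. Integrating twice, we get $\psi(t)\geq\frac18(t/4)^2\psi(t)^{-3}$. Thus $|\omega(t)|\leq12/t$.

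If $t_1>3t/4$, then $\dot\psi(t_1)\leq0$. Let $t_2=t_1-1/M\geq t/2$. Since $\psi$ decreases on $[t_2,t_1]$,
\[
\frac M2\,\psi(t_2)\geq-\dot\psi(t_2)\geq\frac1{4M\psi(t_2)^3}.
\]
Hence $|\omega(t_2)|\leq\sqrt2M$, and $|\omega(t)|\leq|\omega(t_1)|\leq\sqrt2\,eM$.

In both cases $|\omega(t)|\leq Ct^{-\nu}$. This completes the proof of \eqref{eq:decay}.\qed

\section{Examples}
\label{sec:examples}

The examples below are not used in the proofs. They indicate why each of the two scales is needed.

\medskip
\textbf{Example 1. Expanding blow-up for $a$ slightly below $3/2$.}
The exact solutions of \cite{HQS1} have the form
\[
\omega(x,t)=\lambda(t)\,\Omega\big(x/\lambda(t)^k\big),\qquad\lambda(t)=(1-t/t_*)^{-1},
\]
where $\Omega$ is odd and compactly supported, and $k\to+\infty$ as $a\uparrow3/2$. At the origin, $U$ is proportional to $\lambda$ and $D$ to $\lambda^{2-k}$. Thus, for any given $p$ and for $a$ close enough to $3/2$, $U^pD\to0$ there while the solution blows up. On the line, then, a bound on $U^pD$ at a particle does not bound $U$. The factor $e^{\cL}$ restores the coercivity \eqref{eq:coercive}.

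\medskip
\textbf{Example 2. H\"older continuous data.}
For large $a$, the blow-up solutions of \cite{EJ} start from data which behave like $-\operatorname{sgn}(x)|x|^\beta$ near the origin, with $\beta>0$ small. For $\beta\leq1/2$ we have $\int\tilde f^2d\mu=+\infty$ at $x=0$, so the inner scale is zero and transport cannot enlarge it. As in \cite{SS}, the local shape of the data at the point of greatest strain separates blow-up from global existence. In particular, some smoothness is necessary in Theorem \ref{thm:main}.

\appendix

\section{Local existence and continuation}

We recall the standard argument, noting why the possible growth of $u$ at infinity does no harm. Only derivatives of $u$ occur in the $H^k$ energy estimate, which reads
\begin{equation}
\label{eq:energy}
\frac d{dt}\|\omega\|_{H^k}\leq C_{a,k}\big(\|u_x\|_\infty+\|\omega\|_\infty\big)\|\omega\|_{H^k},\qquad k\geq1.
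\end{equation}
Since $u$ is Lipschitz, its flow is defined on all of $\R$, and
\begin{equation}
\label{eq:cauchy}
\omega(\gamma(\alpha,t),t)=\omega_0(\alpha)\,\gamma_\alpha(\alpha,t)^{1/a},\qquad
\gamma_\alpha=\exp\Big(a\int_0^tu_x(\gamma,s)\,ds\Big).
\end{equation}
Hence $\omega$ and its derivatives remain rapidly decreasing while the Sobolev norms are finite.

The iterates $\omega^{j+1}_t+au^j\omega^{j+1}_x=u^j_x\omega^{j+1}$ obey the corresponding bounds on a time interval depending only on $a$ and $\|\omega_0\|_{H^1}$. They converge in $L^2$, because $|u^j-u^{j-1}|\leq|x|^{1/2}\|\omega^j-\omega^{j-1}\|_2$ and $|x|^{1/2}\omega_x^j$ is bounded in $L^2$. The same estimate gives uniqueness.

Suppose that $t_*<+\infty$ and $u_x$ is bounded above. By \eqref{eq:cauchy}, $\|\omega\|_\infty$ and $\|\omega\|_2$ are bounded on $[0,t_*)$. The logarithmic estimate
\[
\|H\omega\|_\infty\leq C\|\omega\|_2+C(1+\|\omega\|_\infty)\ln\big(e+\|\omega\|_{H^1}\big),
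\]
together with \eqref{eq:energy} and Gronwall's inequality, then bounds every Sobolev norm. So the solution extends beyond $t_*$, a contradiction. This proves \eqref{eq:cont}.

\section{Proof of Lemma \ref{lem:var}}

The equation for $Q$ gives $(e^{-\xi/4}/Q)_\xi=-\frac14e^{-\xi/4}|g|/Q^2$, and $Q$ has a positive limit at $+\infty$. Therefore
\begin{equation}
\label{eq:total}
\frac14\int_\xi^\infty e^{(\xi-\eta)/4}\,\frac{g_++g_-}{Q^2}\,d\eta=\frac1{Q(\xi)},
\end{equation}
which shows that $0\leq\kappa\leq1/Q$. Next,
\[
Q(\eta)=qe^{(\xi_1-\eta)/4}+\frac14\int_{\xi_1}^\eta e^{(\xi-\eta)/4}|g(\xi)|\,d\xi.
\]
As $g$ has finitely many zeros, dominated convergence allows us to differentiate $|g|$ and $g_+$ under the integral sign. We find
\[
\frac{\partial\cN}{\partial q}=-\int_{\xi_1}^\infty e^{(\xi_1-\eta)/4}\,\frac{g_+}{Q^2}\,d\eta
\]
and, after changing the order of integration,
\[
\frac{\partial\cN}{\partial\tau}=\int_{\xi_1}^\infty
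\left(\frac{\mathbf 1_{\{g>0\}}}Q-\frac{\operatorname{sgn}g}4\int_\xi^\infty e^{(\xi-\eta)/4}\,\frac{g_+}{Q^2}\,d\eta\right)g_\tau\,d\xi.
\]
By \eqref{eq:total}, the first expression lies in $[-4/q,0]$, and the bracket in the second equals $\kappa$.

For $\cL$, choose $\xi_1$ to the left of all the zeros and let $q=Q(\xi_1)$ be given by \eqref{eq:Q}. Then $\cL=\xi_1+4\ln q+\cN(q,g)$. By \eqref{eq:total}, $4/q+\partial\cN/\partial q=4\kappa(\xi_1)$. Finally,
\[
4\kappa(\xi_1)\frac{dq}{d\tau}=\int_{-\infty}^{\xi_1}\kappa(\xi_1)\,e^{(\xi-\xi_1)/4}g_\tau\,d\xi
=\int_{-\infty}^{\xi_1}\kappa\,g_\tau\,d\xi.
\]
Adding $\partial\cN/\partial\tau$ gives the formula for $d\cL/d\tau$.\qed

\end{document}
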